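# Signed hierarchies and large surgeries on links

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a closed 3-manifold with $b_1(Y)>0$, and let $L\subset Y$ be a link with irreducible exterior whose components span $H_1(Y;\mathbb Q)$. We show that all sufficiently large surgeries on $L$, with arbitrary signs, carry taut foliations, unless some embedded sphere meets $L$ coherently. The link is not assumed to be fibered or transverse to a foliation, and $Y$ may be reducible.

## 1 Introduction

Gabai's theory produces taut foliations from homology classes. Dehn surgery usually destroys these classes. This paper determines a general setting in which the foliations survive.

All 3-manifolds are compact and oriented. Foliations are cooriented, of codimension one and of class $C^0$. A foliation of a closed manifold is *taut* if every leaf meets a closed transversal.

The basic result on this question is due to T. Li and R. Roberts.

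**Theorem 1.1** [LR] *If $K$ is a nontrivial knot in $S^3$, every surgery on $K$ with slope close enough to $0$ carries a taut foliation.*

Seen from the zero surgery $Y$, this is a statement about large surgeries on the dual knot. It raises a general problem. Given a link in a manifold with positive first Betti number, do its large surgeries carry taut foliations?

Roberts [Ro] and Kalelkar–Roberts [KaR] answered this for sections of surface bundles of positive genus. Li and Roberts note that their method applies whenever the exterior has a well-groomed hierarchy meeting the boundary only in circles. For knots in $S^3$, such a hierarchy comes from Gabai's proof of Property R [Ga3]. T. Massoni [Ma] treated knots transverse to a taut foliation. Massoni and J. Zung [MZ] describe the multislopes realized by foliations transverse to a given flow.

An arbitrary link comes with none of these structures, and the ambient manifold may have no taut foliation at all. We show that the only possible obstruction is a sphere.

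Adapting a term of [MZ], call a link $L\subset Y$ *spherical* if some embedded 2-sphere, transverse to $L$ and not disjoint from it, meets each component of $L$ always with the same sign. The sphere is allowed to miss some components. It is necessarily nonseparating.

**Theorem 1.2** *Let $Y$ be a closed connected 3-manifold with $b_1(Y)>0$. Let $L=L_1\cup\dots\cup L_k$ be a framed link with irreducible exterior, whose components span $H_1(Y;\mathbb Q)$. If $L$ is not spherical, there exists $N$ such that, for all rational numbers $r_1,\dots,r_k$ with $|r_j|\geq N$, the surgered manifold $Y_L(r_1,\dots,r_k)$ carries a taut foliation transverse to the dual link.*

The spanning hypothesis isolates the interesting case. Without it, every surgery has $b_1>0$, and [Ga1] applies whenever the surgery is irreducible.

The two other homological hypotheses cannot be dropped. Large positive surgeries on the right-handed trefoil are L-spaces. So are the large surgeries of equal sign on three fibers of $S^2\times S^1$ [LS].

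When $Y$ has no $S^1\times S^2$ summand, no link is spherical. In any $Y$, a link is non-spherical if its exterior is hyperbolic and its meridians have length at least $6$ on disjoint horospherical tori [Ag, La].

**Corollary 1.3** *The manifolds of Theorem 1.2 carry universally tight, weakly fillable contact structures of both signs, and are not L-spaces.*

The theorem can also be read backwards. Suppose that $L$ satisfies its first hypotheses and has a sequence of L-space surgeries whose coefficients all tend to infinity in absolute value. Then $Y$ contains a sphere meeting $L$ coherently.

The proof has two parts. In the first, we prescribe a sign on each boundary torus of the exterior. We then build a sutured hierarchy whose foliation spirals along that torus with that sign. This is the main new ingredient, and it replaces the requirement that the hierarchy meet the boundary in circles. Planar surfaces appear as the obstruction, as they do in [Ga3].

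In the second part, we change the boundary slopes and push the resulting holonomy along the leaves into regions which absorb it. This follows Li's work on laminar branched surfaces [Li], and the absorption is an infinite repetition in the manner of [Ga4]. Related perturbation results are obtained in [MZ] through contact geometry. The argument given here is elementary and does not use them.

We obtain no estimate for $N$, and we leave the spherical case open.

**Question 1.4** Suppose that $L$ is spherical, but that its exterior also contains a connected norm-minimizing surface of positive genus with coherent meridional boundary. Do all large surgeries carry taut foliations?

## 2 Sutured manifolds and foliations

Throughout, $X$ is the exterior of $L$. Its boundary tori are $T_1,\dots,T_k$, and $\mu_j\subset T_j$ is the meridian of $L_j$.

A *$\mu$-surface* is a connected, oriented, properly embedded surface in $X$ with nonempty boundary, which meets each $T_j$ in a possibly empty family of coherently oriented meridians. The hypotheses of Theorem 1.2 give three facts.

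- Some nonzero class in $H^1(X;\mathbb Z)$ vanishes on all the $\mu_j$.
- Every closed connected orientable surface in $X$ separates.
- Every $\mu$-surface has positive genus.

In particular $X$ is not a solid torus, so $\partial X$ is incompressible.

We use the language of [Ga1]; see also [Ju, Section 2]. The boundary of a sutured manifold $V$ consists of *sutures*, which are annuli and tori, and of a surface $R(V)=R_+\cup R_-$. A decomposing surface $\Sigma$ meets a toral suture in coherently oriented essential circles. It meets an annular suture either in spanning arcs or in circles oriented like the core. If the decomposition $V\rightsquigarrow V'$ is taut, then $\Sigma$ is incompressible, and the components of $V'$ are $\pi_1$-injective in $V$.

**Theorem 2.1** [Ga2, Lemma 0.7], [Ga1, Theorem 4.2] *Let $V$ be a connected taut sutured manifold with nonempty boundary.*

(a) *Every nonzero class in $H^1(V;\mathbb Z)$ is dual to a surface $\Sigma$ which gives a taut decomposition and is groomed. This means that $\Sigma$ meets each component $R$ of $R(V)$ in one of two ways: in parallel, coherently oriented, nonseparating circles, or in arcs which meet each component of $\partial R$ always with the same sign.*

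(b) *There is a finite sequence of taut decompositions from $V$ to a product. Each decomposing surface is connected, has nonempty boundary, and meets each component of $R$ in parallel, coherently oriented, nonseparating circles or arcs.*

For $V\subset X$, closed components of $\Sigma$ separate, and we discard them in (a). This changes neither the class nor tautness [Ga1, Lemma 3.5].

We call the components of $\partial\Sigma\cap R(V)$ *steps*. Cutting along the steps divides each component of $R(V)$ met by $\Sigma$ into *treads*. The decomposition creates a strip of suture along one side of each step. We call this strip a *riser*, and that side the *high* side.

In both parts of Theorem 2.1:

$$\text{every tread lies on the high side of at least one step.}\tag{2.1}$$

This is clear for a parallel nonseparating family. In the remaining case, a tread contains a segment of $\partial R$ between two consecutive endpoints of the same sign. It therefore lies on the high side of one of the two corresponding arcs.

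Our foliations come with a smooth oriented line field, called *vertical*. The leaves are locally graphs of continuous functions in the vertical direction. On a sutured manifold, the components of $R(V)$ are leaves. Annular sutures are fibered by vertical intervals, and toral sutures by vertical circles. On a product $Q\times I$, the vertical is the $I$ direction and $Q\times\partial I$ consists of leaves.

**Lemma 2.2** *Let $Q$ be a compact connected surface and $e\subset\partial Q$ an arc. Every foliation of $\partial Q\times I$ can be modified over $e$ so that it extends to $Q\times I$.*

*Proof.* The surface $Q$ retracts onto the union of $\partial Q\setminus\operatorname{int}e$ with finitely many arcs. Use the product foliation over these arcs, and pull back by the retraction. ∎

## 3 Signed hierarchies

We start from $V_0=X$, with all of $\partial X$ as sutures. We consider sequences of decompositions $V_i\rightsquigarrow V_{i+1}$, along surfaces $\Sigma_i$ supplied by Theorem 2.1, which cut the toral sutures only along meridians.

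The *boundary sutures* of $V_i$ are the tori $T_j$ which have not been cut, and the annuli obtained from the others by cutting along circles only. All other sutures are called *free*. The boundary annuli in a given $T_j$ have coherently oriented cores. When a boundary annulus is crossed by arcs, its pieces become parts of free sutures.

Call a component of some $\Sigma_i$ *horizontal* if its boundary consists of circles lying in boundary sutures. It is then a $\pi_1$-injective $\mu$-surface, and so has positive genus.

**Lemma 3.1** (a) *Every component of $R(V_i)$ is adjacent to a free suture or is a copy of a horizontal surface.*

(b) *Every component of $X\setminus V_i$ contains a horizontal surface.*

*Proof.* (a) By (2.1), a component of $R(V_{i+1})$ which contains a tread is adjacent to a riser. Any other component is either an untouched component of $R(V_i)$, or a copy of a component of $\Sigma_i$ bounded by circles in the sutures. The claim follows by induction.

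(b) In the given component of $X\setminus V_i$, take a component of some $\Sigma_l$ with $l$ minimal. It meets neither $R(V_l)$ nor a free suture, for it would then be attached to an earlier surface. ∎

Fix signs $\sigma_1,\dots,\sigma_k\in\{\pm1\}$. Our convention for duality is that $\alpha(\gamma)>0$ when the boundary of a surface dual to $\alpha$ crosses the oriented curve $\gamma$ from right to left.

A class $\alpha\in H^1(V_i)$ is *admissible* if:

- $\alpha(\mu_j)=0$ for every toral suture $T_j$;
- $\sigma_j\alpha(\gamma)\geq0$ for the oriented core $\gamma$ of every boundary annulus in $T_j$.

A groomed surface dual to an admissible class meets toral sutures only in meridians. If it crosses a boundary annulus in $T_j$, then all its arcs cross with sign $\sigma_j$.

**Proposition 3.2** *There is a finite sequence of taut groomed decompositions $X=V_0\rightsquigarrow\dots\rightsquigarrow V_m$, dual to admissible classes, such that $V_m$ has no boundary suture.*

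*Proof.* **Step 1** (Cores). Let $\partial_0V_i$ be the closure of the complement of the boundary sutures in $\partial V_i$. Cut $V_i$ along a system of disjoint compressing discs for $\partial_0V_i$ until no further compression is possible. The pieces which contain a boundary suture are the *cores* of $V_i$.

For a core $W$, let $\partial_0W$ be the complement of its boundary sutures in $\partial W$. We push this surface slightly into $V_i$, so that it is properly embedded in $X$. The core $W$ is irreducible, and both $W$ and the components of $\partial_0W$ are $\pi_1$-injective in $X$. No component of $\partial_0W$ is a disc or a sphere. Also $\partial_0W\neq\emptyset$ if $i\geq1$.

The manifold $V_i$ is recovered from its pieces by attaching 1-handles. Cohomology classes given on the cores therefore extend simultaneously to $V_i$.

**Step 2** (Choice of the class).

**Claim 3.3** *Every core $W$ carries a nonzero admissible integral class.*

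For $i=0$ we have $W=X$, and the claim is the hypothesis $b_1(Y)>0$.

Let $i\geq1$. Let $\widehat W$ be obtained by filling the toral sutures of $W$ along their meridians. Let $c_1,\dots,c_s$ be the cores of the boundary annuli of $W$, each with its orientation multiplied by the corresponding $\sigma_j$. We look for a nonzero $\alpha\in H^1(\widehat W)$ with all $\alpha(c_l)\geq0$. These inequalities are rational, so a real solution suffices.

Suppose that there is none. Then the $c_l$ span $H_1(\widehat W;\mathbb R)$. By convex duality, they also satisfy a relation

$$\textstyle\sum_l m_lc_l=0,\qquad m_l>0.\tag{3.1}$$

Let $g\geq1$ be the total genus of $\partial\widehat W$, so that $b_1(\widehat W)\geq g$. The $c_l$ are disjoint, so their span $\Lambda\subset H_1(\partial\widehat W;\mathbb R)$ is isotropic and has dimension at most $g$. Hence $\Lambda$ is Lagrangian and maps isomorphically onto $H_1(\widehat W;\mathbb R)$. In particular $s\geq1$.

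This has two consequences. First, every component of $\partial_0W$ is planar, since a handle would give two classes orthogonal to $\Lambda$ with nonzero intersection number.

Second, (3.1) already holds in $H_1(\partial\widehat W;\mathbb R)$. Thus

$$\textstyle\sum_l m_lc_l=\partial\sum_\Omega n_\Omega\Omega,$$

where $\Omega$ runs over the components of $\partial\widehat W\setminus\bigcup c_l$. The coefficient $n_\Omega$ jumps by $m_l>0$ across $c_l$. In the component of $\partial\widehat W$ containing $c_1$, choose $\Omega$ with $n_\Omega$ maximal. Every oriented boundary circle of $\Omega$ is then one of the $c_l$, with its given orientation.

The curves $c_l$ on a given torus are coherently oriented. So $\Omega$, pushed into $X$, is a planar $\mu$-surface. This contradiction proves the claim.

As long as $V_i$ has a boundary suture, we choose an admissible class $\alpha_i$ which is nonzero on every core. We then decompose by Theorem 2.1(a).

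**Step 3** (Termination). Let $W'$ be a core of $V_{i+1}$. It is disjoint from $\partial_0V_i$, and $\partial_0W'$ is incompressible in the irreducible manifold $V_i$. An innermost disc argument gives an isotopy of $V_i$, fixed on the boundary, which moves $W'$ off the discs of Step 1. Thus $W'$ is moved into a core $W$ of $V_i$, which we call its *parent*.

The class $\alpha_i$ vanishes on $W'$ and not on $W$. Hence

$$\pi_1(W')\to\pi_1(W)\ \text{ is not surjective.}\tag{3.2}$$

**Claim 3.4** *If $W$ is a parent, no component of $\partial_0W$ is a boundary-parallel annulus of $X$.*

Such an annulus would cut off a solid torus $U$ whose fundamental group is generated by some $\mu_j$.

If $W\subset U$, then $\pi_1(W)$ is generated by $\mu_j$. So $W$ has no toral suture, and $\alpha_i$ is nonzero on all its boundary annuli. They are all crossed by $\Sigma_i$, and $W$ is not a parent.

If $W$ lies outside $U$, then $U\cap T_j$ contains the end of a boundary annulus of $V_i$. So $U$ meets, and hence contains, a component of $X\setminus V_i$. By Lemma 3.1(b), $U$ then contains a $\pi_1$-injective surface of positive genus, which is impossible. This proves the claim.

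Suppose now that the process never stops. For every $n$, taking successive parents and composing the isotopies gives nested submanifolds

$$W_1\supset W_2\supset\dots\supset W_n,$$

all of them parents. By Claim 3.4, the surfaces $\partial_0W_i$ form a disjoint system of incompressible, boundary-incompressible surfaces.

By Kneser–Haken finiteness [Ja], all but at most $h$ complementary regions of such a system are products between two of its surfaces, where $h$ depends only on $X$. So for all but $h$ values of $i$, the set $W_i\setminus W_{i+1}$ is a union of products.

For such an $i$, these products cannot all join $\partial_0W_i$ to $\partial_0W_{i+1}$, by (3.2). Since $W_i$ is connected, one of them has both ends on $\partial_0W_{i+1}$. Its middle surface $\Omega_i$ is disjoint from $W_{i+1}$, and is met exactly once by some loop in $W_i$. The intersection matrix of these surfaces and loops is triangular with nonzero diagonal. Thus $n-1-h\leq b_1(X)$, which fails for large $n$. ∎

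We complete the sequence by Theorem 2.1(b), and obtain a hierarchy ending in a product all of whose sutures are free.

## 4 Gluing

Consider a foliation of a boundary annulus, or of a torus $T_j$, whose closed leaves are meridians. We say that it *turns positively* if its other leaves drift to the left when followed along the meridian. It *turns negatively* if they drift to the right. This does not depend on the orientation chosen for the meridian.

**Proposition 4.1** *There is a foliation $\mathcal F$ of $X$, transverse to $\partial X$, with the following properties.*

1. *On $T_j$, the closed leaves are meridians, each met once by each vertical circle. They form a nonempty countable family, and $\mathcal F$ turns with sign $\sigma_j$.*
2. *There are finitely many compact leaves, all of them $\mu$-surfaces. Every leaf has one of them in its closure.*
3. *Every compact leaf contains a one-holed torus $H$ with the following property. For some basis $a,b$ of $H_1(H;\mathbb Z)$, every loop in one of the classes $a$, $b$, $a-b$ has holonomy which is contracting on both sides.*

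*Proof.* **Step 1** (Spiraling). We use Gabai's construction [Ga1, Section 5], keeping track of the boundary. Let $V\rightsquigarrow V'$ be a decomposition of the hierarchy, along a surface $\Sigma$ dual to $\alpha$, and suppose that $V'$ is foliated.

Choose vertical fibrations of the sutures of $V$, positively transverse to $\partial\Sigma$. On a torus which is cut, take circles meeting each meridian once. After applying a diffeomorphism of $V'$ supported near its sutures, we may assume that the vertical of $V'$ agrees with these fibrations.

Glue the two copies of $\Sigma$. Over each component $R$ of $R(V)$ met by $\Sigma$, the boundary of the resulting manifold is a staircase, made of the treads and the risers.

We add a *layer* to this staircase by placing a block $Q\times I$ on each tread $Q$. Where $Q$ is on the low side of a step, the side of the block is glued to the riser and inherits its foliation. Where $Q$ is on the high side, the side of the block becomes a new riser.

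A circle of $\partial Q$ which lies on a boundary annulus in $T_j$ gives an annular side of the block. We foliate this side so that it turns with sign $\sigma_j$ and has no interior closed leaf. We give the remaining sides product foliations. By (2.1) and Lemma 2.2, these data extend over the block after a modification on a new riser.

The new boundary is a staircase of the same shape. We add infinitely many layers, with thicknesses tending to zero, and then $R$ as a limit leaf. This foliates $V$. The construction has two features.

(i) A leaf which meets a layer passes through a riser into the next layer. It therefore accumulates on $R$.

(ii) Near $R$, following a loop $c\subset R$ changes the number of the layer by $\pm\alpha(c)$, with a sign depending only on $R$. The class $\rho=\pm\alpha|_R$ is nonzero, and the holonomy of $c$ is contracting whenever $\rho(c)>0$.

Starting from the product foliation at the end of the hierarchy, we obtain foliations of all the $V_i$.

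**Step 2** (The boundary). We check by descending induction that, on each boundary annulus in $T_j$, the foliation turns with sign $\sigma_j$ and has countably many closed leaves.

If $\Sigma$ does not cross the annulus, then the annulus is the closure of a union of boundary annuli of $V'$ and of sides of blocks. The assertion follows.

If $\Sigma$ crosses it, all the arcs have sign $\sigma_j$. Along the annulus, each block then has an old riser at one end and a new riser at the other. A leaf moving in one direction therefore climbs through all the layers towards $R_+$, and in the other direction towards $R_-$. No interior leaf is closed. The leaves drift in the same direction as the arcs of $\partial\Sigma$, that is, with sign $\sigma_j$.

Every $T_j$ is cut along meridians at some stage. This gives (1).

**Step 3** (The compact leaves). We claim that every leaf in $V_i$ meets a free suture or has a horizontal surface in its closure. This holds for the final product.

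For the inductive step, take a leaf in $V$. If it is a component of $R(V)$, we use Lemma 3.1(a). If it meets a layer, then by (i) it accumulates on a component $R$ of $R(V)$. Either $R$ is horizontal, or $R$ reaches a free suture, and then so does the leaf.

Otherwise the leaf comes from a leaf of $V'$ and meets no riser. A leaf which meets an annular suture runs all the way around it. So any free suture of $V'$ which it meets contains no riser, and lies in a free suture of $V$. This proves the claim.

Since $X$ has no free suture, we obtain (2).

**Step 4** (Contraction on both sides). Let $S$ be a compact leaf. Each of its sides is eventually met by a decomposing surface, because no boundary annulus survives. By (ii), the two sides come with nonzero classes $\rho_1,\rho_2\in H^1(S)$.

The surface $S$ has positive genus, so its nonseparating simple closed curves generate $H_1(S)$. We can therefore choose one-holed tori $H_1,H_2\subset S$ such that $\rho_l$ is nonzero on $H_l$.

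Let $\widehat S$ be $S$ capped with discs. The group $H^1(\widehat S)$ surjects onto the first cohomology of each $H_l$. Hence there is a primitive class $\tau\in H^1(\widehat S;\mathbb Z)$ whose restriction to $H_l$ is independent of $\rho_l$, for $l=1,2$. It is dual to a nonseparating simple closed curve $c\subset S$.

Replace $S$ by $S\times I$, foliated as follows. Decompose along $c\times I$. By Lemma 2.2, foliate the resulting product so that each boundary annulus turns with the prescribed sign, without interior closed leaves. Then apply Step 1.

Properties (1) and (2) are preserved. The leaf $S$ has been replaced by two compact leaves. The $l$-th of them has the class $\rho_l$ on one side and $\pm\tau$ on the other. These two classes are both positive on a nonempty open cone in the first homology of $H_l$. This cone contains an integral basis, which we write as $b$, $a-b$. This gives (3). ∎

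## 5 Absorption lemma

Call a leaf of $\mathcal F$ *generic* if it has no closed boundary component. Only countably many leaves are not generic, and each leaf meets a vertical segment in a countable set. So generic leaves meet every vertical segment densely.

Let $S$ be a compact leaf, with $H$, $a$, $b$ as in Proposition 4.1. Cut $H$ along two disjoint arcs dual to $a$ and $b$. This gives an octagon $D$ whose sides are, in cyclic order,

$$e_a,\ s_1,\ e_b,\ s_2,\ e_a',\ s_3,\ e_b',\ s_4 .$$

The $s_l$ lie on $\partial H$. A loop which leaves $D$ through $e_a$ and returns through $e_a'$ has class $a$, and similarly for $b$. We stretch $H$ along a band so that a subarc of $s_1$, and no other part of $\partial D$, lies on $\partial X$.

Thicken $D$ to a product $D\times J$ of plaques of $\mathcal F$. Here $J$ is a short vertical interval containing a point of $S$ in its interior, and with endpoints in generic leaves.

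In $X$, the side $e_a\times J$ is identified with $e_a'\times f_a(J)$, and $e_b\times J$ with $e_b'\times f_b(J)$, where $f_a$ and $f_b$ are the holonomy maps. The maps $f_b$ and $f_b^{-1}f_a$ are contracting on both sides, so

$$f_a(J)\subset\operatorname{int}f_b(J),\qquad f_b(J)\subset\operatorname{int}J.\tag{5.1}$$

The image $A$ of $D\times J$ is called an *absorber*. Its vertical boundary consists of the four rectangles $s_l\times J$, together with the four rectangles left uncovered in $e_a'\times J$ and $e_b'\times J$. We call $s_3\times J$ the *forbidden side*. We fix pairwise disjoint absorbers, one for each compact leaf.

**Lemma 5.1** *Give each rectangle of the vertical boundary of $A$ a foliation for which its top and bottom edges are leaves. Assume that this foliation is $\mathcal F$ on the forbidden side. Then these data extend over $A$, in such a way that every leaf of the extension meets $\partial X$.*

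*Proof.* Let $u_l\in\operatorname{Homeo}_+(J)$ be the given holonomy along $s_l$, so that $u_3=\mathrm{id}$. We are free to choose the holonomies $h$ along $e_a$ and $\kappa^{-1}$ along $e_b$.

Let $\hat h$ and $\hat\kappa^{-1}$ be the holonomies along $e_a'$ and $e_b'$, read against the cyclic order. They satisfy

$$\hat hf_a=f_ah,\qquad \hat\kappa f_b=f_b\kappa,$$

and they are prescribed outside $f_a(J)$ and $f_b(J)$ respectively. The foliation extends over $D\times J$ exactly when the holonomy around $\partial D$ is trivial. This condition reads

$$h=u_1^{-1}\kappa\,u_2^{-1}\,\hat h\,\hat\kappa^{-1}u_4^{-1}.\tag{5.2}$$

Define two embeddings of $J$ into its interior by

$$p=u_4\hat\kappa f_a=(u_4f_b)\,\kappa\,(f_b^{-1}f_a),\qquad q=u_1^{-1}\,\kappa\,(u_2^{-1}f_a).$$

The second expression for $p$ uses (5.1). For fixed $\kappa$, equation (5.2) is equivalent to two conditions:

- $hp=qh$;
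- $h$ agrees with a prescribed increasing homeomorphism $J\setminus\operatorname{int}p(J)\to J\setminus\operatorname{int}q(J)$.

Suppose that $\bigcap_np^n(J)$ and $\bigcap_nq^n(J)$ are single points. Then these conditions have a solution. Indeed, the formula $hp^n=q^nh$ extends the prescribed map to the complement of the fixed point of $p$, and we send that point to the fixed point of $q$.

It remains to choose $\kappa$ so that both intersections are points. Write $p=g_1\kappa g_1'$ and $q=g_2\kappa g_2'$, as displayed above, and put $\varphi_l=g_l'g_l$. The images of $g_1'$ and $g_2'$ lie in a compact interval $C\subset\operatorname{int}J$.

Use $w=\mathrm{id}+\varphi_1+\varphi_2$ as a new coordinate on $J$. Choose $\kappa$ so that $w\circ\kappa$ is affine on $C$, with slope at most $1/2$. Since all the maps are increasing,

$$|w\kappa\varphi_l(x)-w\kappa\varphi_l(y)|\leq\tfrac12|\varphi_l(x)-\varphi_l(y)|\leq\tfrac12|w(x)-w(y)|.$$

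So both maps $\kappa\varphi_l$ are contractions. We have $p^{n+1}=g_1(\kappa\varphi_1)^n\kappa g_1'$, and similarly for $q$. Hence both intersections are points.

Finally, every plaque of the new foliation of $D\times J$ meets $\partial X$ over $s_1$. ∎

## 6 Flexibility along the boundary

**Proposition 6.1** *There is a finite union $Z\subset\partial X$ of compact arcs, contained in non-closed leaves of $\mathcal F|_{\partial X}$, with the following property. Let $\mathcal G$ be a foliation of $\partial X$ which is transverse to the vertical and whose leaves contain the arcs of $Z$. Then $\mathcal G$ extends to a foliation of $X$ all of whose leaves meet $\partial X$.*

*Proof.* **Step 1** (Boxes). We decompose the closure of the complement of the absorbers into finitely many *boxes* $D^2\times I$. The boxes have disjoint interiors, are foliated by plaques, and have their horizontal faces in generic leaves.

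To do this, take a finite cover by small boxes whose vertical sides are in general position. From each box, remove the absorbers and the preceding boxes. What remains is a finite union of products of a planar region with an interval, which we subdivide.

The vertical boundaries of the boxes and absorbers meet along finitely many rectangles. Those which do not lie on a forbidden side are called *windows*.

**Step 2** (Paths to the absorbers). We ignore the finitely many leaves which contain a horizontal face. We claim that there exists $d$ such that every remaining plaque is joined to an absorber by a leafwise path crossing at most $d$ windows.

Take an interior vertical fiber of a box. By Proposition 4.1(2), each point of this fiber is joined within its leaf to the interior of an absorber. Choose the path in general position with respect to the vertical sides. Its lifts to nearby leaves also end in the absorber, and cross the vertical sides a bounded number of times. By compactness of the fiber, this bound can be taken uniform.

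Stop each lifted path at its first contact with an absorber. Suppose that this contact is on a forbidden side. Then follow that side in the leaf, just outside the absorber, up to one of its ends. There the vertical boundary continues with another rectangle, through which the path can enter. This adds a bounded number of crossings, and proves the claim.

**Step 3** (Doors). We now cut the boxes horizontally into finitely many sub-boxes, each with a rank between $1$ and $d$. The absorbers have rank $0$.

Suppose that the pieces of rank less than $l$ have been defined. Consider the remaining plaques which are adjacent to one of these pieces through a window. Up to finitely many plaques, they form a finite union of intervals in each box. Subdivide these intervals so that each is adjacent to a single piece of lower rank, through a single window. Their closures define the sub-boxes of rank $l$.

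By Step 2, the sub-boxes of rank at most $d$ contain a dense set of plaques. Their union is closed, so they fill all the boxes.

Each sub-box thus has a *door*. This is a rectangle of full height in its vertical boundary, which also lies in the vertical boundary of one piece of lower rank. No door lies on a forbidden side. All the new horizontal faces lie in the same leaves as the old ones, hence in generic leaves.

Let $Z$ be the intersection with $\partial X$ of all the horizontal faces of sub-boxes and absorbers.

**Step 4** (Extension). Put $\mathcal G$ on $\partial X$, and keep $\mathcal F$ on all the other vertical faces. Since $\mathcal G$ contains $Z$, the vertical boundary of each sub-box is foliated with its top and bottom circles as leaves.

Treat the sub-boxes in order of decreasing rank. By Lemma 2.2, the foliation extends over a sub-box after a modification on its door. This modification affects only one other piece, which has lower rank and has not yet been treated. At the end, apply Lemma 5.1 to the absorbers.

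The resulting foliations agree on common vertical faces and are tangent to the horizontal faces. They therefore define a foliation of $X$. Every leaf passes through successive doors into an absorber, and so meets $\partial X$. ∎

## 7 Control of the slopes

**Lemma 7.1** *Let $f$ be a lift of an orientation-preserving circle homeomorphism. Assume that $f\geq\mathrm{id}$ and that $f$ has a fixed point. Let $E$ be a finite set of non-fixed points of the circle. For every sufficiently small rational number $p/q>0$, there is a lifted circle homeomorphism $g$ which agrees with $f$ over $E$ and satisfies $g^q=\mathrm{id}+p$.*

*Proof.* Let $\psi_t$ be the flow of a nonnegative vector field on the circle which vanishes exactly on $E$. Put $f_t=f\circ\psi_t$. Then $f_t=f$ over $E$, and $f_t>\mathrm{id}$ for $t>0$.

The translation number of $f_t$ is continuous in $t$, vanishes at $t=0$, and is positive at $t=1$. If $p/q$ is small and in lowest terms, it is therefore the translation number of some $f_t$. Moreover $q>|E|$.

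A periodic orbit of $f_t$ cuts the circle into $q$ arcs, which are cyclically permuted. One of them, $I$, has interior disjoint from $E$. On $I$, precompose $f_t$ with the inverse of its first return map to $I$. The result is the required $g$. ∎

*Proof of Theorem 1.2.* Fix signs $\sigma_1,\dots,\sigma_k$. Let $\mathcal F$ and $Z$ be given by Propositions 4.1 and 6.1.

On $T_j$, the foliation is the suspension of a homeomorphism of a vertical circle. Orient this circle in the direction of the drift. The homeomorphism then has a lift $f\geq\mathrm{id}$ with fixed points.

Take a thin vertical annulus in $T_j$, foliated as a product. The set $Z$ meets it at a finite set $E$ of heights, none of which is fixed by $f$. Let $g$ be given by Lemma 7.1. In the annulus, insert the linear isotopy from the identity to $f^{-1}g$. This isotopy fixes $E$. We obtain a foliation of $T_j$ by circles, which is transverse to the vertical and contains $Z\cap T_j$.

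In this way we realize every rational slope close enough to $\mu_j$ on the side determined by $\sigma_j$. The choices on the different tori are independent.

By Proposition 6.1, these boundary foliations extend over $X$. We extend further by meridian discs over the filling tori. Every leaf meets $\partial X$, and therefore meets a component of the dual link, which is a closed transversal. So the foliation is taut.

There are only $2^k$ choices of signs, and the theorem follows. ∎

*Proof of Corollary 1.3.* The foliation has a leaf with contracting holonomy, through the fixed point found in Lemma 5.1. So it is not the foliation of $S^2\times S^1$ by spheres.

After an isotopy, its leaves are smooth with continuous tangent plane field [Ca], and a closed transversal passes through every point [CKR]. The Eliashberg–Thurston theorem, in the form proved by Bowden [Bo] and Kazez–Roberts [KR], then gives universally tight, weakly fillable contact structures of both signs. Together with [OS], it also shows that the manifold is not an L-space. ∎

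## References

[Ag] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000).

[Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).

[Ca] D. Calegari, *Leafwise smoothing laminations*, Algebr. Geom. Topol. 1 (2001).

[CKR] V. Colin, W. Kazez, R. Roberts, *Taut foliations*, Comm. Anal. Geom. 27 (2019).

[Ga1] D. Gabai, *Foliations and the topology of 3-manifolds*, J. Differential Geom. 18 (1983).

[Ga2] D. Gabai, *Foliations and the topology of 3-manifolds II*, J. Differential Geom. 26 (1987).

[Ga3] D. Gabai, *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987).

[Ga4] D. Gabai, *Taut foliations of 3-manifolds and suspensions of $S^1$*, Ann. Inst. Fourier 42 (1992).

[Ja] W. Jaco, *Lectures on three-manifold topology*, CBMS 43, Amer. Math. Soc. (1980).

[Ju] A. Juhász, *The sutured Floer homology polytope*, Geom. Topol. 14 (2010).

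[KaR] T. Kalelkar, R. Roberts, *Taut foliations in surface bundles with multiple boundary components*, Pacific J. Math. 273 (2015).

[KR] W. Kazez, R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).

[La] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000).

[Li] T. Li, *Laminar branched surfaces in 3-manifolds*, Geom. Topol. 6 (2002).

[LR] T. Li, R. Roberts, *Taut foliations in knot complements*, Pacific J. Math. 269 (2014).

[LS] P. Lisca, A. Stipsicz, *Ozsváth–Szabó invariants and tight contact 3-manifolds III*, J. Symplectic Geom. 5 (2007).

[Ma] T. Massoni, *Taut foliations and contact pairs in dimension three*, preprint (2024).

[MZ] T. Massoni, J. Zung, *Ziggurats, taut foliations, and contact structures*, arXiv:2608.30031.

[OS] P. Ozsváth, Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).

[Ro] R. Roberts, *Taut foliations in punctured surface bundles I*, Proc. London Math. Soc. 82 (2001).
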